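# Nearly Optimal Grid Theorems for $H$-minor-free Graphs and for All Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a graph on $t$ vertices, and let $G$ exclude both $H$ and the $(k\times k)$-grid as a minor. Gorsky, Stamoulis, Thilikos, and Wiederrecht proved that $G$ has treewidth $\mathcal O(t^2k+t^{2304})$. We give three better bounds:
$$\sqrt g\,\mathrm{polylog}(g)\cdot k+\mathcal O(t^{118}),\qquad (t+|E(H)|)\,\mathrm{polylog}(t)\cdot k,\qquad k^2\,\mathrm{polylog}(k),$$
where $g$ is the orientable genus of $H$. In the first bound, the coefficient of $k$ is optimal up to the logarithmic factor for every non-planar $H$. The second bound has no additive term. The third does not involve $H$ at all. It lowers the exponent in the Grid Theorem from $6$ to the optimal value $2$.

## 1 Introduction

Large grids are the canonical obstructions to small treewidth. We write $\mathsf{tw}(G)$ for the treewidth of $G$ and call the $(k\times k)$-grid the *$k$-grid*. Branchwidth and treewidth differ by at most a constant factor [RS91], so all bounds below apply to both.

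### 1.1 The Grid Theorem and its linear variant

Robertson and Seymour [RS86] showed that graphs without a $k$-grid minor have treewidth bounded by a function of $k$. Robertson, Seymour, and Thomas [RST] proved that this function is $\Omega(k^2\log k)$ and suggested that this may be the truth, whereas Demaine and Hajiaghayi [DH05] conjectured $\Theta(k^3)$. The first polynomial upper bound is due to Chekuri and Chuzhoy [CC16]. Up to logarithmic factors, the exponent was lowered to $9$ by Chuzhoy and Tan [CT] and recently to $6$ by Hajiaghayi [Haj].

If $G$ also excludes a $t$-vertex graph $H$, the dependence on $k$ becomes linear [DH08]. Kawarabayashi and Kobayashi [KK] obtained $2^{\mathcal O(t\log t)}k$. Gorsky, Stamoulis, Thilikos, and Wiederrecht [GSTW] obtained $\mathcal O(t^2k+t^{2304})$. Their coefficient of $k$ grows linearly with the genus of the surfaces involved, as does the earlier bound for embedded graphs [DFHT].

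### 1.2 Combinatorial results

In the following, $c$ is an absolute constant and $k,t\ge2$.

**Theorem 1.1.** Let $H$ be a $t$-vertex graph, and let $g$ be the maximum of $2$ and the orientable genus of $H$. Every $H$-minor-free graph without a $k$-grid minor has treewidth $\mathcal O(\sqrt g\log^c g\cdot k+t^{118})$.

**Theorem 1.2.** Let $H$ be a $t$-vertex graph. Every $H$-minor-free graph without a $k$-grid minor has treewidth $\mathcal O((t+|E(H)|)\log^c t\cdot k)$.

**Theorem 1.3.** Every graph without a $k$-grid minor has treewidth $\mathcal O(k^2\log^c k)$.

Theorem 1.3 confirms the suggestion of [RST] up to the power of the logarithm, and it refutes the cubic lower bound conjectured in [DH05]. The square root in Theorem 1.1 is also necessary.

**Proposition 1.4.** For every $H$ of orientable genus $g\geq1$ and every $k\ge2$, some $H$-minor-free graph without a $k$-grid minor has treewidth $\Omega(k\cdot\min\{k,\sqrt g\})$.

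The genus-dependent bound in [GSTW] is stated in terms of the Euler genus of $H$. However, projective-planar graphs can have arbitrarily large orientable genus [ABY], so Proposition 1.4 shows that the orientable genus is the correct parameter. For $K_t$ both are $\Theta(t^2)$, and this is the only case of their theorem that we use.

**Future directions.** For $H=K_t$ one would like the bound $t\,\mathrm{polylog}(t)\cdot k$ for all $k$. We do not prove this. Our results determine the extremal treewidth up to logarithmic factors when $k\le t$ and when $k\ge t^{117}$. In between, they leave a gap of at most a factor $t\,\mathrm{polylog}(t)$. We do not optimise $c$ and make no algorithmic claims.

**Related work.** Hajiaghayi [Haj] shows that an unproved packing hypothesis would give exponent $3$ in the Grid Theorem. Marx, Pilipczuk, and Węgrzycki [MPW] study grid-like certificates for weighted treewidth and show that these also lose a factor depending on the genus.

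Several of our tools adapt known ideas. The extremal clustering in Section 4.1 follows [CC16] and the well-linked decompositions of [CKS]. Splitting a highly connected graph into random layers, one for each round of the cut-matching game, is due to Rao and Zhou [RZ]. Lemma 2.1 is a variant of the deletable edge lemma used in [CC16]. Lemma 3.2 combines the contraction argument for clique minors from [RS95] with routing by random walks [BFU]. Claim 4.4 uses a form of Karger's matroid sampling [Kar], and Lemma 5.1 is essentially due to Thomassen [Tho]. Thickened expanders like those in Proposition 1.4 appear in a Riemannian setting in [Gu].

### 1.3 Sketch of our proof

Suppose that $G$ has treewidth $w$, and ignore logarithmic factors. Fix a scale $d$ and cut $G$ into well-linked clusters with about $d$ boundary edges. We apply the theorem of [GSTW] inside each cluster with a *polylogarithmic* value of $t$, for which its additive term is harmless. Each cluster then contains a $d$-grid, or a clique minor in which paths can cross.

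This leads to a dichotomy (Section 4). Either every graph of size $w/d$ is a minor of $G$, or $G$ contains $w/d$ disjoint $d$-grids that can be reached independently. At the threshold value of $d$ we have both. We may then join $w/d^2$ of the grids by $w/d$ disjoint paths with prescribed ends, which produces a $\sqrt w$-grid (Section 5).

On a surface of genus $g$ we pass to a coarse version of $G$ with treewidth about $g$, in which each path represents $w/g$ parallel paths. We find a $\sqrt g$-grid there and thicken it (Section 6). The Local Structure Theorem transfers this to $H$-minor-free graphs (Section 7).

## 2 Preliminaries

Logarithms are binary and all hidden constants are absolute. For $S\subseteq V(G)$, let $\partial S$ be the set of edges with exactly one end in $S$, and let $\delta(S)=|\partial S|$. The number of edges between $X$ and $Y$ is $e(X,Y)$. A graph is an *$\alpha$-expander* if $\delta(S)\geq\alpha|S|$ whenever $S$ contains at most half of the vertices. A *model* of a minor consists of disjoint trees, its *branch sets*, and one connecting edge for each edge of the minor. A graph is *$\rho$-universal* if it contains every graph with at most $\rho$ vertices and at most $\rho$ edges as a minor. Walls may be subdivided.

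**Well-linked weightings.** A *separation* is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its *separator* is $A\cap B$ and its *order* is $|A\cap B|$. The *corners* of $(A,B)$ and $(A',B')$ are $(A\cup A',B\cap B')$ and $(A\cap A',B\cup B')$. Their orders have the same sum as the original two orders.

A weighting $\mu\colon V(G)\to\mathbb R_{\ge0}$, with total weight $|\mu|$, is *well-linked* if $\min\{\mu(A),\mu(B)\}\le|A\cap B|$ for every separation. We call $(A,B)$ *small* if $\mu(A)\le|A\cap B|$. A set is well-linked if its indicator function is.

We use the following standard facts [Reed]. A well-linked weighting satisfies $|\mu|\le3(\mathsf{tw}(G)+1)$, and every graph has a well-linked set of size $\Omega(\mathsf{tw}(G))$. If $T$ is well-linked, any two $s$-element subsets of $T$ are joined by $s$ disjoint paths. In particular, $\delta(S)\ge\min\{|S\cap T|,|T\setminus S|\}$.

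**Rank.** Let $\mu$ be well-linked and $\theta=\lfloor|\mu|/4\rfloor$. Define $\mathrm{rk}(X)$ as the minimum of $\theta$ and the orders of all small separations $(A,B)$ with $X\subseteq A$. Then
$$\min\{\theta,\mu(X)\}\le\mathrm{rk}(X)\le|X|.$$
The corners of two small separations of order less than $\theta$ are small, since their second sides have weight more than $2\theta$. Hence $\mathrm{rk}$ is submodular and is the rank function of a matroid (compare [RS91]). Its independent sets are called *free*. A small side of order $s$ contains at most $s$ vertices of a free set, so free sets are well-linked.

**Lemma 2.1.** If $T$ is well-linked in $G$, then $T$ is well-linked in an induced subgraph $G'$ such that $\mathsf{tw}(G'[A])=\mathcal O(|A\cap(B\cup T)|)$ for every separation $(A,B)$ of $G'$.

*Proof.* Choose $G'$ minimal such that $T$ is well-linked in it. Put $F=G'[A]$, $Y=A\cap(B\cup T)$, and $y=|Y|$. Suppose that $F$ has a well-linked set $W$ with $|W|>4y$.

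Among the $W$-small separations $(M,M')$ of $F$ with $Y\subseteq M$, choose one of minimum order, and then with $M$ maximal. Since $(Y,A)$ is a candidate, its order is at most $y$. Pick $v\in W\setminus M$, and note that $v\notin T$. By minimality, $G'$ has a separation $(C,D)$ with $v\in C\cap D$ and at least $|C\cap D|$ vertices of $T$ on each side. Let $(C_0,D_0)$ be its restriction to $F$.

If a separation $(C',D')$ of $F$ has $C\cap Y\subseteq C'$ and $D\cap Y\subseteq D'$, then substituting it for $(C_0,D_0)$ gives a separation of $G'$ in which neither side has lost a vertex of $T$. So $(C_0,D_0)$ has minimum order among such separations. In particular its order is at most $y$, and by symmetry we may assume that it is $W$-small.

The corner $(C_0\cup M,D_0\cap M')$ is $W$-small because $|W|>4y$. Its first side contains $v$, so its order exceeds that of $(M,M')$. The other corner therefore has smaller order than $(C_0,D_0)$, a contradiction. ∎

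A *core* of $(G,\mu)$ is a graph $G'$ given by Lemma 2.1 for a free set of size $\theta$ in the support of $\mu$. Thus
$$\mathsf{tw}(G')+1\geq\theta/3,\qquad \mathsf{tw}(G'[A])=\mathcal O(|A\cap B|)\ \text{ for every small separation $(A,B)$ of $G$.}\tag{1}$$

**External tools.**

**Proposition 2.2** (Gorsky, Stamoulis, Thilikos, and Wiederrecht [GSTW])**.** Graphs excluding $K_h$ and the $k$-grid as minors have treewidth $\mathcal O(h^2k+h^{2304})$.

**Proposition 2.3** (Chekuri and Chuzhoy [CC15])**.** Every graph of treewidth $w\ge2$ has a subcubic topological minor with $w^{\mathcal O(1)}$ vertices and treewidth $w/\mathrm{polylog}(w)$.

**Proposition 2.4** (Chuzhoy and Nimavat [CN]; see also [Kri])**.** For $\alpha<1$, every subcubic $\alpha$-expander on $N\geq 2$ vertices is $\Omega((\alpha/3)^{\mathcal O(1)}N/\log N)$-universal.

**Proposition 2.5** (Khandekar, Rao, and Vazirani [KRV])**.** Let $|Y|$ be even. One can adaptively choose $\mathcal O(\log^2|Y|)$ bisections of $Y$ so that, whichever perfect matching across each bisection is supplied in response, the union of the matchings is a $\frac12$-expander.

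**Proposition 2.6** (Karger and Stein [KS])**.** If all cuts of an edge-weighted $n$-vertex graph have weight at least $x>0$, then for each $j\geq1$ at most $n^{\mathcal O(j)}$ cuts have weight at most $jx$.

**Proposition 2.7** (Haxell [Hax])**.** If the vertices of a graph of maximum degree $\Delta$ are partitioned into non-empty classes of size at least $2\Delta$, then some independent set meets every class.

**Proposition 2.8** (Robertson, Seymour, and Thomas [RST])**.** Every planar graph of treewidth $w$ has an $\Omega(w)$-grid minor.

## 3 Routing through expanders and grids

In Sections 3 to 5, $n\geq|V(G)|+2|E(G)|$ is a sufficiently large integer and $\lambda=\lceil\log n\rceil$. We write $x\lesssim y$ for $x\le\lambda^{\mathcal O(1)}y$.

**Lemma 3.1.** If $G$ has a vertex cover of size $\lesssim\mathsf{tw}(G)$, then $G$ is $\rho$-universal for some $\rho\gtrsim\mathsf{tw}(G)$.

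*Proof.* Proposition 2.3 gives a subcubic subgraph of treewidth $w\gtrsim\mathsf{tw}(G)$. Because of the vertex cover, it has $N\lesssim w$ non-isolated vertices. Put $\alpha=w/(2\lambda N)$, and split recursively along cuts with $e(X,Y)<\alpha\min\{|X|,|Y|\}$. Each vertex is on the smaller side at most $\lambda$ times, so at most $w/2$ edges are removed. Some final piece has treewidth at least $w/2$, and Proposition 2.4 applies to it. ∎

### 3.1 Knitted separations

Put $\varepsilon=\lambda^{-3}$. For $N\le n$, let $J_N$ be a regular multigraph on $N$ vertices, of degree $\lambda^{\mathcal O(1)}$, whose random walk matrix $P$ has all non-principal eigenvalues in $[-\varepsilon,\varepsilon]$. A power of a constant-degree expander will do. Every $\rho$-universal graph contains a model of $J_N$ for some $N\gtrsim\rho$.

Write $P(X,Y)=\sum_{x\in X,y\in Y}P(x,y)$. The expander mixing lemma says that
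$$\big|P(X,Y)-|X||Y|/N\big|\le\varepsilon\sqrt{|X||Y|}.$$
It has two consequences.

* **(J1)** Any $N/3$ vertices of $J_N$ induce treewidth $\Omega(N)$. Indeed, any two disjoint sets of more than $\varepsilon N$ vertices are adjacent.
* **(J2)** Given a model of $J_N$, every separation of order $s$ has a side meeting at most $2s$ branch sets. Otherwise $J_N$ has a separation with $2|A\cap B|<|A|\le|B|$. Then $X=A\setminus B$ satisfies $P(X,A)=|X|>|A|/2$ and $|A|\le2N/3$, contrary to the mixing lemma.

Given a model of $J_N$, call $(A,B)$ *light* if $A$ meets at most $N/2$ branch sets. Call $(A,B)$ *knitted* if every subcubic graph $F$ on $A\cap B$ has a model in $G-E(G[A])$ in which each vertex of $F$ lies in its own branch set.

**Lemma 3.2.** Let $(A_0,B_0)$ be a light separation with separator $Z$ of size $z\le\varepsilon N/20$. If no light separation $(A,B)$ with $Z\subseteq A$ has order less than $z$, then $(A_0,B_0)$ is knitted.

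*Proof.* Assume $z\geq1$. Contract edges inside branch sets for as long as the hypothesis is preserved with the same $z$. It suffices to treat the resulting graph. Indeed, a contracted edge inside $A_0$ has an end in $A_0\setminus B_0$, so it is not needed when the contraction is undone.

Call a light separation $(A,B)$ *tight* if $Z\subseteq A$ and its order is $z$. By (J2), the corners of two tight separations are light, and hence tight. So there is a tight $(A^*,B^*)$ such that $A^*$ contains the first side of every tight separation. An edge that could not be contracted has both ends in the separator of a tight separation. Hence every branch set disjoint from $A^*$ is a single vertex.

Let $U\subseteq V(J_N)$ index the at most $2z$ branch sets that meet $A^*$. Call the other vertices of $J_N$ *live*, and regard them as vertices of $G$. We will enlarge $U$. While $|U|\le N/4$, the hypothesis and Menger's theorem give $z$ disjoint paths from $Z$ to live vertices, with no other live vertex on them. Let $Z'$ be their set of ends and put $Y=U\cup Z'$.

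Whenever a live vertex $v$ has $P(v,Y)>8\varepsilon$, move it to $U$. If $v\in Z'$, use an augmenting path to obtain $z$ new paths whose ends include $Z'\setminus\{v\}$. Each step adds one vertex to $Y$. After $3z$ steps we would have $|Y|\le6z$ and $P(Y,Y)>24\varepsilon z$, while the mixing lemma gives $P(Y,Y)\le2\varepsilon|Y|$. So the process stops earlier, with $P(v,Y)\le8\varepsilon$ for all live $v$.

The $z$ paths meet $A_0$ only in their first vertices. It remains to realise $F$ on $Z'$ by internally disjoint walks in $J_N$ whose inner vertices avoid $Y$.

For an edge $ab$ of $F$, take a random walk of length $2\lambda$ from $a$, conditioned to end at $b$. All entries of $P^\lambda$ are $(1\pm o(1))/N$. So the law of either half, read from its end in $Z'$, is at most twice the law of an unconditioned walk. An inner vertex therefore lies in $Y$ with probability at most $32\varepsilon\lambda\le\frac12$. Condition on this not happening.

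Fix $v\notin Y$ and $i\ge1$. Consider the probability that an unconditioned walk from $a$ avoids $Y$ at times $1,\dots,i$ and is at $v$ at time $i$. By induction on $i$, its sum over $a\in Z'$ is at most $8\varepsilon$. Thus the expected number of our walks through $v$ is at most $96\varepsilon\lambda$. Any fixed walk meets the interiors of at most $192\varepsilon\lambda^2\le\frac12$ of them in expectation. Represent the distributions by lists of equal length and apply Proposition 2.7 to the graph of intersections. ∎

**Corollary 3.3.** If $(G,\mu)$ has a $\rho$-universal core, then for some $z\gtrsim\rho$ every small separation of order at most $z$ with a free separator is knitted.

*Proof.* Take a model of $J_N$ in the core with $N\gtrsim\rho$, and put $z=\varepsilon N/20$. By (1) and (J1), a small side of order at most $z$ contains fewer than $N/3$ whole branch sets. So a separation of order at most $z$ is small if and only if it is light. Apply Lemma 3.2. ∎

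### 3.2 Rooting a grid

**Lemma 3.4.** Suppose that $G$ contains a model of the $d$-grid and $z\le d/10$ disjoint paths from a set $Z$ to distinct rows of the model. Then $G$ has a model of the $\lfloor z/8\rfloor$-grid in which every branch set of the first column meets $Z$. It consists of a part of the given model with disjoint pendant paths attached.

*Proof.* A *line* is a row or a column of the model. Choose disjoint paths $P_1,\dots,P_z$ from $Z$ and distinct lines $X_1,\dots,X_z$ such that $P_i$ ends in $X_i$, with the paths of minimum total length. Every line through a non-final vertex of a path is one of the $X_i$, as otherwise that path could be shortened. So at most $2z$ lines meet the paths.

By symmetry, for at least $z/4$ indices $i$, the line $X_i$ is a row and $P_i$ ends in the left half of the model. Put $q=\lfloor z/8\rfloor$. Select $q$ rows, and $q$ columns of the right half, that avoid all the paths.

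Consider the union of the paths and the left half. A set of fewer than $q$ vertices misses $P_i\cup X_i$ for one of the indices above. It also misses a column of the left half and a selected row. By Menger's theorem, this union contains $q$ disjoint paths from $Z$ to the vertices where the selected rows leave the left half. Add the right halves of the selected rows and the selected columns. ∎

## 4 Finding universal minors or many grids

A *$d$-tile* is a set $C\subseteq V(G)$ together with a well-linked weighting of $G[C]$ that has two properties. Every vertex of $C$ incident with $\partial C$ has weight at least $\lambda^{-3}$, and some core has a $d$-grid minor.

**Theorem 4.1.** There is an integer $\Lambda=\lambda^{\mathcal O(1)}$ with the following property. Let $G$ be connected and subcubic, let $T$ be a well-linked set of size $w$, and let $d\ge1$. Then one of the following holds.

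* **(a)** $G$ is $w/(d\Lambda)$-universal.
* **(b)** There are at least $w/(d\Lambda)$ disjoint $d$-tiles $C$, each with $|C\cap T|\le\delta(C)\le d\Lambda$, such that the union of any $j$ of them has rank at least $jd$ with respect to $T$.

The proof occupies this section. We call the vertices of $T$ *terminals* and set
$$\phi=\frac1{100\lambda},\quad\alpha=\lambda^{-3},\quad L=\lambda^3,\quad K=\lambda^7,\quad D=d\lambda^{c_1},\quad m=\Big\lfloor\frac{w}{D\lambda^{c_2}}\Big\rfloor.$$
Here $c_1$ and $c_2$ are large integer constants. They are chosen after the quantity $Q$ of Claim 4.2, which does not depend on them. We may assume $m\ge1$, since otherwise (a) is vacuous for large $\Lambda$. A set is *low* if it contains at most $w/2$ terminals. A low set $S$ contains at most $\delta(S)$ terminals.

### 4.1 Atoms and routers

A set $C$ is *$\phi$-linked* if every partition $C=X\cup Y$ satisfies
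$$e(X,Y)\ge\phi\min\{|\partial X\cap\partial C|,|\partial Y\cap\partial C|\}.$$
Every set $S$ can be partitioned into $\phi$-linked sets $C_i$ with $\delta(C_i)\le\delta(S)$ and $\sum\delta(C_i)\le2\delta(S)$. To see this, split repeatedly along violating partitions. A boundary of size $x_1+x_2$, with $x_1\le x_2$, is replaced by boundaries of sizes $x_1+y$ and $x_2+y$, with $y<\phi x_1$. For $f(x)=x(\lambda+\log x)$, the sum of $f$ over all boundary sizes changes by at most $-x_1+6\lambda y<0$. The bound on $\sum\delta(C_i)$ follows.

Among all partitions of $V(G)$ into low $\phi$-linked sets $C$ with $\delta(C)\le KD$, fix one minimising $\sum\delta(C)$. The partition into singletons is a candidate. The parts are called *atoms*, and they induce connected subgraphs. A *stub* is an end of an edge between two atoms, and $\mathrm{vol}(S)$ is the number of stubs in $S$, with multiplicity. A union $S$ of atoms has at most $\mathrm{vol}(S)$ terminals. By minimality,
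$$\delta(S)\ge\min\{KD,\mathrm{vol}(S)/2\}\quad\text{for every low union $S$ of atoms.}\tag{2}$$

A *router* is a union $R$ of atoms with $\mathrm{vol}(R)>KD$ such that $e(X,Y)\ge\phi\min\{\mathrm{vol}(X),\mathrm{vol}(Y)\}$ for every partition of $R$ into two unions $X,Y$ of atoms. Fix a maximal family of disjoint routers. From now on, only its members are called routers. The atoms outside them are *loose*. Routers and loose atoms are *units*, and units of volume at least $D$ are *hubs*. We have
$$\delta(S)\ge\mathrm{vol}(S)/4\quad\text{for every union $S$ of loose atoms.}\tag{3}$$
Indeed, split $S$ recursively along partitions violating the router inequality. This cuts at most $\phi\lambda\,\mathrm{vol}(S)$ edges. By maximality, each final set has volume at most $KD$, and so it is low. Summing (2) over the final sets gives $\mathrm{vol}(S)\le2\delta(S)+\mathrm{vol}(S)/25$.

For a unit $C$, let $\mu_C(v)=\alpha\,\mathrm{vol}(\{v\})$. This weighting is well-linked in $G[C]$. To check this, take a bipartition of $C$ with $s$ crossing edges, and move each atom to the side holding most of its stubs. This moves at most $s/\phi$ stubs and leaves at most $s+s/\phi$ crossing edges. So one original side has volume at most $3s/\phi^2$. A separation of order $s$ therefore has a side of volume at most $9s/\phi^2+3s\le s/\alpha$. Inside a unit, smallness and freeness refer to $\mu_C$.

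**Claim 4.2.** The core of a router $R$ is $\rho$-universal for some $\rho\gtrsim\mathrm{vol}(R)/D$. Moreover, there is $Q=\lambda^{\mathcal O(1)}$ such that every hub $C$ is a $d$-tile with $\mathrm{vol}(C)\le KDQ$ or is *sound*. Here sound means that every small separation of $G[C]$ with a free separator of size at most $2K+3L\,\mathrm{vol}(C)/(DQ)$ is knitted.

*Proof.* Partition the core of $R$ into the components of its intersections with atoms. Merge adjacent parts as long as their total volume is at most $KD$, and then contract all parts. The parts of volume more than $KD/2$ form a vertex cover of size at most $2\,\mathrm{vol}(R)/(KD)$.

Let $T_R$ be the well-linked set defining the core. The vertices of $T_R$ carry stubs, as do the ends of all edges between parts. Each part has at most $KD$ such vertices. So the weights $|X\cap T_R|/(KD)$ on the parts $X$ are well-linked in the contracted graph. Lemma 3.1 gives the first statement.

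By Corollary 3.3, we can choose $Q$ so that in a router $R$ the knitting property holds up to order $(3L+2)\mathrm{vol}(R)/(DQ)$. Hubs of volume more than $KDQ$ are routers and are therefore sound.

Any other hub needs the property only up to order $(3L+2)K$. By Corollary 3.3, it is sound if its core has a $K_h$-minor for a suitable $h=\lambda^{\mathcal O(1)}$. The core has treewidth $\Omega(\alpha D)$. If it has no $K_h$-minor and $c_1$ is large, Proposition 2.2 gives a $d$-grid minor in it. ∎

If some router has volume more than $w/20$, then (a) holds. We assume otherwise, so every unit is low.

### 4.2 Dealing with tiles

**Claim 4.3.** Either (b) holds, or some union $S_0$ of units contains all unsound hubs and satisfies $\delta(S_0)\le 2mKDQ$ and $|S_0\cap T|\le2mKDQ$.

*Proof.* Take a maximal family $\mathcal Z$ of unsound hubs such that
$$\sigma(S):=\delta(S)-\tfrac D8\,|\{C\in\mathcal Z:C\subseteq S\}|\ \ge\ 0$$
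for every low union $S$ of units. The function $\sigma$ is submodular on unions of units.

Suppose first that $|\mathcal Z|\ge m$. We show that $m$ members of $\mathcal Z$ satisfy (b). Assume that $j\le m$ of them lie in $A$, where $(A,B)$ is a $T$-small separation of order $s<jd$. For a unit $C$ put $s_C=|A\cap B\cap C|$. Let $S$ be the union of the units with $\mathrm{vol}(B\cap C)\le s_C/\alpha$. These include the $j$ hubs. Every other unit has $\mathrm{vol}(A\cap C)\le s_C/\alpha$.

Each edge of $\partial S$ has its inner end in $B$ or its outer end in $A$, so $\delta(S)\le s/\alpha$. Also,
$$|S\cap T|\le s+\sum_{C\subseteq S}\delta(B\cap C)\le3s/\alpha,$$
so $S$ is low. Now $\sigma(S)\geq0$ gives $s\ge\alpha jD/8\ge jd$, a contradiction.

Suppose now that $|\mathcal Z|<m$. By maximality, each unsound hub outside $\mathcal Z$ lies in a low union of units with $\sigma<D/8$. Take a minimal family of such sets covering these hubs, and let $S_1,\dots,S_q$ be any $q\le m$ of its members. By induction and submodularity, their union is low and has $\sigma\le qD/8$, and hence $\delta\le mD/4$.

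Let $X_j$ be the set of vertices in at least $j$ of these sets, and put $P_i=S_i\setminus X_2$. Let $e^*$ count the edges between different sets $P_i$. Comparing contributions edge by edge gives
$$2e^*+\sum_j\sigma(X_j)\le\sum_i\sigma(S_i)\le qD/8.$$
By minimality each $P_i$ contains a hub, so (2) yields
$$qD/2\le\sum_i\delta(P_i)\le\delta(X_1)+\delta(X_2)+2e^*\le(q+2m)D/8.$$
Thus $q<m$, and so the whole cover has fewer than $m$ members. Let $S_0$ be the union of the cover and $\mathcal Z$. ∎

We assume that $S_0$ exists and prove (a).

### 4.3 Sampling links between routers

Consider the multigraph obtained by contracting every unit. A *link* is a path in it between two distinct routers whose inner vertices are loose atoms.

By (3), there is an acyclic integral flow into the routers, with at most $4$ on each edge, in which every loose atom $C$ has net outflow $\delta(C)$. Start mass $\delta(C)$ at each loose atom $C$, and let it move along outgoing edges in proportion to their flow. At every loose atom, the inflow is at most $3/4$ of the outflow. By induction, the mass that visits a loose atom after at least $j$ steps is at most $(3/4)^j$ times its outflow. So total mass at most $\frac12$ takes more than $4\lambda$ steps.

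Let $\Pi_C$ be this random path from $C$, conditioned on having length at most $4\lambda$. For a router $C$, let $\Pi_C$ be trivial. Every edge $e$ satisfies $\sum_C\delta(C)\Pr[e\in\Pi_C]\le8$.

For each edge $CC'$ between units, sample $\Pi_C$ and $\Pi_{C'}$ independently. If they end in different routers, extract a link from the resulting walk. The *weight* of a link is the expected number of edges producing it. Links of positive weight have length at most $9\lambda$, and the links through any edge have total weight at most $9$.

For a set $X$ of routers, let $\mathrm{cut}(X)$ be the weight of the links with exactly one end in $X$. Let $q_C$ be the probability that $\Pi_C$ ends in $X$, and put $\pi(X)=\sum_C|C\cap T|\,q_C$. Then $\pi$ is a measure of total mass $w$. Each router $R$ has $\pi(R)\le9\,\mathrm{vol}(R)$. The routers in $S_0$ have total mass at most $|S_0\cap T|+8\delta(S_0)\le w/2$.

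For every non-empty proper set $X$ of routers,
$$\mathrm{cut}(X)\ge KD/4\qquad\text{and}\qquad\min\{\pi(X),w-\pi(X)\}\le4\,\mathrm{cut}(X).\tag{4}$$
To see this, note that the edge $CC'$ contributes $q_C(1-q_{C'})+q_{C'}(1-q_C)$ to $\mathrm{cut}(X)$. Let $S$ be the union of the units with $q_C\ge\frac12$. Edges of $\partial S$ contribute at least $\frac12$, so $\delta(S)\le2\,\mathrm{cut}(X)$. Both $S$ and its complement contain a router, so (2) gives the first inequality. Every edge at $C$ contributes at least $\min\{q_C,1-q_C\}$, so $|\pi(X)-|S\cap T||\le2\,\mathrm{cut}(X)$. The second inequality now follows because $T$ is well-linked.

Partition every hub into connected *ports* of volume between $D$ and $4D$, by repeatedly cutting minimal subtrees of volume at least $D$ off a spanning tree. Every other unit is a single port. Two links *conflict* if they have stubs in a common port. The links conflicting with a given link, including itself, have total weight at most $18\lambda\cdot4D\cdot9\le\lambda^2D$. Put $\beta=1/(100L\lambda^2D)$.

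**Claim 4.4.** There is a set of pairwise non-conflicting links, coloured with $L$ colours, such that:

1. for every set $X$ of routers, at least $\beta\,\mathrm{cut}(X)$ links of each colour leave $X$;
2. at most $K$ links pass through any loose atom;
3. at most $\delta(S_0)/D$ links use an edge of $\partial S_0$;
4. the ends of the links in any router form a free set.

*Proof.* The weights are rational. Replace each link by $M$ times its weight many copies, for a common denominator $M$. Each copy conflicts with at most $\chi=M\lambda^2D$ copies. Choose a conflict-free set $I$ of copies with probability proportional to $(2\chi)^{-|I|}$. Independently discard each member of $I$ with probability $\frac12$, and colour the others uniformly at random.

Suppose that some copies have been tested for membership in $I$. Any untested copy belongs to $I$ with conditional probability at most $1/(2\chi)$. Chernoff's bound and Markov's inequality therefore give properties 2 and 3 with probability $1-o(1)$.

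Now take an untested copy that conflicts with no known member of $I$. With probability at least $\frac12$, no other copy conflicting with it lies in $I$. So it belongs to $I$ with probability at least $1/(6\chi)$. Within any set $\mathcal X$ of copies, we can go on testing such copies until we have made $|\mathcal X|/2$ tests or found $|\mathcal X|/(2\chi)$ members. Hence $|I\cap\mathcal X|\ge|\mathcal X|/(24\chi)$, except with probability $\exp(-\Omega(|\mathcal X|/\chi))$.

It follows that property 1 fails for a given $X$ and colour with probability $\exp(-\Omega(\beta\,\mathrm{cut}(X)))$. Since $\beta KD=\Omega(\lambda^2)$, a union bound using (4) and Proposition 2.6 gives property 1 with probability $1-o(1)$.

Finally, let $Z_R$ be the set of ends of members of $I$ in a router $R$. They lie in distinct ports, so $|Z_R|\le\mathrm{vol}(R)/D\le\lfloor|\mu_R|/4\rfloor$. Suppose that $Z\subseteq Z_R$ lies in a small side of order $s$. At most $s$ of its ports meet the separator. Each of the others lies in the small side and has weight at least $\alpha D$. So $|Z|\le s+s/(\alpha D)$, and the nullity $\nu(Z)=|Z|-\mathrm{rk}(Z)$ is at most $|Z|/(\alpha D)$.

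The union of the circuits in $Z$ has the same nullity as $Z$. Hence at least $\alpha D\,\nu(Z)$ elements of $Z$ lie in circuits of $Z$. Let $f(x)$ be the expected nullity when each element of $Z_R$ is kept with probability $x$. Then $xf'(x)$ is the expected number of kept elements that lie in kept circuits, so $xf'(x)\ge\alpha Df(x)$. Thus $f(\frac12)\le2^{-\alpha D}n$, and property 4 holds with probability $1-o(1)$. ∎

### 4.4 Building an expander

For each colour $i$ we define a graph $\Gamma_i$. Replace every router $R$ by a clique of $b(R)=\lceil\mathrm{vol}(R)/(DQ)\rceil$ *clones*. For every link of colour $i$, add a vertex adjacent to all clones of its two ends. Put $\tau=\beta/(10Q)$, and spread the weight $\tau\pi(R)$ evenly over the clones of $R$. Each clone receives at most $\frac12$.

This weighting is well-linked in $\Gamma_i$. Indeed, let $(A,B)$ have order $s$, and let $X$ be the set of routers with a clone in $A\setminus B$. A link of colour $i$ leaving $X$ either lies in the separator or leads to a router all of whose clones do. A router $R$ is the end of at most $Qb(R)$ links, so at most $Qs$ such links leave $X$. By (4) and Claim 4.4, one of $A\setminus B$ and $B\setminus A$ has weight at most $4\tau Qs/\beta\le s/2$. The separator also has weight at most $s/2$.

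Let $Y$ be a maximal set of clones of routers outside $S_0$ that is free in every $\Gamma_i$. Each such clone is spanned by $Y$ in one of the $L$ matroids. One of these spans has weight at least $\tau w/(2L)$, so $|Y|\ge\tau w/(2L)\gtrsim w/D$. Drop one element if $|Y|$ is odd.

Apply Proposition 2.5 to $Y$, answering the $i$-th bisection with disjoint induced paths in $\Gamma_i$. This takes at most $L$ rounds. The resulting expander has maximum degree at most $L$, and so it has treewidth $\Omega(|Y|/L)$. Delete the matching edges whose paths contain a link through $\partial S_0$. There are at most $2mKQ$ of them. For large $c_2$, the remaining graph on $Y$ still has treewidth $\Omega(|Y|/L)$.

This graph is a minor of the following subcubic graph $\Phi$. Take the disjoint union of the remaining path systems, with a copy of $Y$ for each round, and join the copies of each $y\in Y$ by a path. All links and clones in $\Phi$ avoid $S_0$, so they involve only sound hubs. We realise $\Phi$ in $G$ one unit at a time.

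* In a router $R$, the clones and link ends used by $\Phi$ form a subcubic graph on at most $3Lb(R)$ vertices. Extend the free set of link ends to a free set $Z$ with one further vertex for each used copy of a clone. Soundness, applied to $(Z,R)$, realises this graph.
* A unit that is not a hub is connected and is used by at most one link.
* In a loose hub, the links have at most $2K$ stubs. Take a small separation $(A,B)$ of minimum order with all these stubs in $A$. Its separator is free. Otherwise it lies in $A'$ for a small separation $(A',B')$ of smaller order, and $(A\cup A',B\cap B')$ contradicts minimality. Since $\alpha D>2K$, no port is contained in $A$. So we can continue from each stub inside its port to the first vertex of $A\cap B$. Different links use different ports, and soundness joins the vertices reached by the same link.

Thus $G$ has a minor on $|Y|$ vertices with treewidth $\gtrsim|Y|\gtrsim w/d$. Lemma 3.1 gives (a), which completes the proof of Theorem 4.1. ∎

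## 5 Constructing a grid

For Section 6 we also need to control how our grid is drawn. A subgraph of a graph drawn in a surface is *flat* if each component of its regular neighbourhood has genus zero. A brick of a wall is *inner* if it is at least three bricks away from the perimeter.

**Lemma 5.1.** If a wall is drawn in a surface of Euler genus $g$, then all but $\mathcal O(g)$ of its inner bricks bound faces of the wall that are discs.

*Proof.* Choose a constant fraction of the exceptional bricks so far apart that deleting them leaves the wall connected. Cutting along those that are one-sided or have wall edges on both sides leaves the surface connected. So there are at most $g$ of these. Each remaining chosen brick is a boundary component of a face that is not a disc. As the wall is connected, Euler's formula shows that such faces have at most $g$ boundary components in total. ∎

**Theorem 5.2.** There are constants $C,c$ such that every graph $G$ of treewidth at least $Ck^2\log^ck$ has a model of the $k$-grid. If $G$ is drawn in an orientable surface of genus at most $k^2$, the model can be chosen flat.

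*Proof.* We may assume that $k$ is large and, after deleting vertices, that $\mathsf{tw}(G)\le k^3$. Apply Proposition 2.3 and then Lemma 2.1. We may now assume that $G$ is connected and subcubic, that $\lambda=\mathcal O(\log k)$, and that $G$ itself satisfies the conclusion of Lemma 2.1 for a well-linked set $T$ of size $w$. By choosing $c$, we can make $w/k^2$ exceed any fixed power of $\lambda$. Take $\Lambda\ge\lambda^4$ as in Theorem 4.1, and let $d\geq1$ be the least integer such that $G$ is $w/(2d\Lambda)$-universal.

**Case 1: $d\le\Lambda$.** Then $G$ is $\lambda k^2$-universal, so it contains the grid. For flatness, take a plane wall with $\mathcal O(k^2)$ vertices that has the $k$-grid as a minor. At each vertex of degree three, insert a $K_{2,2}$ that allows two of its edges to be exchanged. The result is subcubic, so $G$ contains a subdivision of it. Set each switch so that the cyclic order at its vertex agrees with the plane drawing. In an orientable surface these cyclic orders determine the regular neighbourhood, so the wall obtained is flat.

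**Case 2: $d>\Lambda$.** By the choice of $d$, the graph $G$ is not $w/(d\Lambda)$-universal. So Theorem 4.1(b) provides tiles.

If a drawing is given, choose a wall of order $\Omega(d)$ in the core of each tile. The genera of their neighbourhoods sum to at most $k^2$, so at least half of them have genus at most $d/\Lambda$. Keep only those tiles. In each wall, delete the edges of the non-inner bricks and of the bricks excepted by Lemma 5.1. What remains is flat and has treewidth $\Omega(d)$. By Proposition 2.8, it contains a flat model of an $\Omega(d)$-grid.

If $d\ge\lambda k$, one tile suffices. Otherwise put
$$e=\lfloor d/\lambda^4\rfloor,\qquad q=\lceil k/e\rceil,\qquad j=2\Lambda q^2\lesssim k^2/d^2.$$
Let $U$ be the union of $j$ tiles. Both $\delta(U)$ and $|U\cap T|$ are at most $jd\Lambda\lesssim k^2/d$. This is smaller than $w/d$ by any desired power of $\lambda$.

*Routing outside the tiles.* Take a model of $J_N$ in $G$ with $N\gtrsim w/d$. By Lemma 2.1 we have $\mathsf{tw}(G[U])=\mathcal O(jd\Lambda)$. So by (J1), fewer than $N/3$ branch sets lie inside $U$. At most $\delta(U)$ others meet $U$. By (J1) and Lemma 3.1, $G-U$ has a model of $J_{N'}$ with $N'\gtrsim w/d$.

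Give weight $\frac12$ to one vertex of each branch set of this new model. By (J2), this weighting is well-linked in $G-U$, and a separation of order at most $jd$ is small if and only if it is light.

The set of neighbours of $U$ has rank at least $jd$ for this weighting. Otherwise it lies in $A$ for a light separation $(A,B)$ of $G-U$ of order less than $jd$. Then $\mathsf{tw}(G[B])=\Omega(N')$, so $(B,A\cup U)$ is not $T$-small by Lemma 2.1. Hence $(A\cup U,B)$ is $T$-small, contrary to (b).

Let $Z$ be a free set of $jd$ neighbours of $U$. By Lemma 3.2, every matching on $Z$ can be realised by disjoint paths in $G-U$.

*Routing inside the tiles.* Choose one edge from each vertex of $Z$ to $U$. No tile receives more than $d\Lambda$ of these edges, so at least $q^2$ tiles receive at least $d/2$ of them. In such a tile $C$, their ends have weight at least $z=\lfloor d/(6\lambda^3)\rfloor$.

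There are $z$ disjoint paths in $G[C]$ from these ends to a set containing one vertex from each row of the grid model. Otherwise, Menger's theorem gives a separation of order less than $z$ whose side containing the ends is not small. Its other side is then small and contains all rows and columns that avoid the separator, contrary to (1).

Lemma 3.4 now gives a $20e$-grid model in $C$ whose first column is joined to distinct vertices of $Z$. Inside it, take a central $e$-grid, and lead the $4e$ grid edges leaving it along disjoint paths to the first column and on to $Z$.

Arrange these $q^2$ small grids in a $q\times q$ array, and join neighbouring ones by disjoint paths in $G-U$. This gives a model of the $qe$-grid. If a drawing is given, each small grid has the cyclic orders of its standard plane drawing, up to reflection. We label all of them in agreement with the orientation of the surface before choosing the matching. The resulting model is then flat. ∎

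This proves Theorem 1.3.

## 6 Grids in graphs of bounded Euler genus

**Theorem 6.1.** Every graph of Euler genus at most $g$, where $g\geq2$, and of treewidth $w$ has a grid minor of side $\Omega(w/(\sqrt g\log^cg))$.

We use two results on partitions.

**Proposition 6.2** (Chang, Conroy, Le, Milenković, Solomon, and Than [CCL+])**.** For every $r\ge1$, the vertices of a planar graph can be partitioned into sets inducing connected subgraphs of diameter at most $r$, such that any two vertices at distance at most $r$ are at distance $\mathcal O(1)$ once these sets are contracted.

**Proposition 6.3** (Lee and Sidiropoulos [LS]; Conroy and Filtser [CF])**.** For every $r\ge1$, a graph of Euler genus at most $g$ has a random partition of its vertices in which any two vertices of a part are at distance at most $r$, and each edge joins different parts with probability $\mathcal O(\log g/r)$.

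We may assume that $g$ is large. Put $r=\lfloor w/(g\log^{c_3}g)\rfloor$ for a large constant $c_3$. If $r\le\log^2g$, then Theorem 1.3 gives a grid of side $\sqrt w/\mathrm{polylog}(g)$, which suffices. So let $r>\log^2g$.

Take $G$ connected and 2-cell-embedded in a surface $\Sigma$, and let $R$ be its radial (vertex–face incidence) graph. The faces of $R$ are quadrilaterals and correspond to the edges of $G$.

If $R$ has a non-contractible cycle of length at most $10r$, delete the vertices of $G$ on it and pass to a component of maximum treewidth. This component embeds in a surface of smaller Euler genus. Repeating this costs $\mathcal O(gr)\le w/2$ in treewidth. If we reach the sphere, Proposition 2.8 applies. So we may assume that $\Sigma$ is not the sphere and that all closed walks in $R$ of length at most $10r$ are contractible.

### 6.1 A coarse version of the graph

Homotopies of walks keep their ends fixed. For a set $S$ of faces of $R$, let $\partial S$ be the set of edges of $R$ with a face of $S$ on exactly one side.

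**Lemma 6.4.** There is a set $E_0\subseteq E(R)$ such that:

1. every path of length at most $r$ in $R$ is homotopic to a walk with $\mathcal O(1)$ steps outside $E_0$;
2. every set $S$ of faces satisfies $|\partial S|\le\mathcal O(r)\cdot(|\partial S\setminus E_0|+g)$.

*Proof.* Let $X$ be a subgraph of $R$ with the fewest edges whose complement in $\Sigma$ is an open disc. By Euler's formula, some non-empty set $B\subseteq V(X)$ of size $\mathcal O(g)$ contains all vertices whose degree in $X$ is not two.

Let $P$ be a path of length at most $r$ that meets $X$ exactly in its ends, and suppose that one end $x$ has distance more than $r$ from $B$. Then $P$ splits the disc in two. The edges with different halves on their two sides form a subgraph with even degrees that contains $P$. From $x$, this subgraph follows a path $P'$ in $X$ until it reaches $B$ or the other end of $P$.

Replacing $P'$ by $P$ again leaves a single open disc, so $|P'|\le|P|$. Hence $P'$ does not reach $B$, and it joins the ends of $P$. Since $P\cup P'$ is short, we obtain:

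> $(*)$ Such a path $P$ is homotopic to a path in $X$ that is no longer than $P$.

Next we grow a subgraph $F$, starting from the vertex set $B$. Take a breadth-first forest of $R$ rooted at $V(F)$. Each edge outside $F$ and the forest, together with the two root paths from its ends, forms a walk. Suppose that for some such edge, with both ends within distance $3r$ of $F$, this walk is not homotopic to a walk in $F$. Then add the walk to $F$ and recompute the forest.

Consider the sum of $1-2\chi(f)$ over the faces $f$ of $F$ that are not discs, where $\chi$ is the Euler characteristic. It is non-negative, and initially $\mathcal O(g)$. Each step cuts one such face into at most two faces and raises the total Euler characteristic by one. If two faces arise, neither is a disc, by the choice of the walk. So the sum decreases, and the process ends with $|E(F)|=\mathcal O(gr)$.

Let $N$ be the set of vertices within distance $2r$ of $F$. We let $E_0$ consist of:

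* the edges of $F$ and the edges of the breadth-first forest inside $N$;
* the edges of the paths forming $X-N$, except for every $r$-th edge of each path;
* a breadth-first tree of each part given by Proposition 6.2 for $R-N-V(X)$, which lies in the disc $\Sigma\setminus X$.

By the stopping condition, every walk of length at most $r$ with both ends in $N$ is homotopic to a walk in $E_0$. Given a path as in statement 1, treat its portion between its first and last vertex in $N$ in this way. At most two paths outside $N$ remain. In each of them, the portion between the first and last vertex in $X$ is homotopic, by $(*)$, to a walk of length at most $r$ in $X$. Treat the portion of this walk between its first and last vertex in $N$ as before. The rest of it reduces to at most two paths in $X-N$, each with $\mathcal O(1)$ edges outside $E_0$.

What is left consists of $\mathcal O(1)$ edges and $\mathcal O(1)$ paths in $R-N-V(X)$. Proposition 6.2 handles the paths, because walks in a disc with the same ends are homotopic. This proves statement 1.

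The set $E_0\setminus E(F)$ is a forest of rooted trees of depth at most $2r$, and all vertices of $F$ are roots. All degrees in $\partial S$ are even. So every forest edge of $\partial S$ lies on the root path from an end of an edge of $\partial S\setminus E_0$. This proves statement 2. ∎

Let $\Gamma$ be the dual of $R$ with the duals of $E_0$ deleted. It has maximum degree at most four, and its vertices are the edges of $G$. Take a well-linked set $T$ of size $\Omega(w)$ in $G$, and assign each of its vertices to an incident edge.

Suppose that a set $S\subseteq V(\Gamma)$ and its complement each receive at least $|T|/4$ vertices. Then at least $|T|/4$ vertices of $G$ are incident with both, so $|\partial S|\ge|T|/4$. By Lemma 6.4, $\Omega(w/r)$ edges of $\Gamma$ leave $S$.

Choose local orientations at the vertices of $\Gamma$ that agree along as many edges as possible, and keep only those edges. At least half of every cut is kept, since otherwise we could reverse the orientations on one side. The resulting graph has treewidth $\Omega(w/r)=\Omega(g\log^{c_3}g)$. Its regular neighbourhood is orientable and has genus at most $g$. By Theorem 5.2, $\Gamma$ contains a flat wall $W$ of order $\ell=\Theta(\sqrt g)$.

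### 6.2 Thickening the wall

**Lemma 6.5.** $G$ has a planar subgraph of treewidth $\Omega(\ell r/\log g)$.

*Proof.* Let $\Pi$ be a regular neighbourhood of $W$ that avoids $V(R)$. Its boundary circles correspond to the faces of the plane wall, that is, to the vertices of the dual triangulation of the sphere.

Wrap the square occupied by the plane wall around a sphere of radius $\Theta(\ell)$ centred at $0\in\mathbb R^3$, collapsing its perimeter to a point. This assigns to each boundary circle $b$ a point $h(b)$ of that sphere. Adjacent faces receive points at distance at most one, and the piecewise linear extension of $h$ winds once around $0$.

*A slowly varying map.* Let $\tilde\Sigma$ be the universal cover and $\tilde R$ the lift of $R$. Let the surfaces $\Pi_i$ be the components of the preimage of $\Pi$, and call the components of its complement *regions*. Every boundary component of a surface $\Pi_i$ separates $\tilde\Sigma$, so the incidence graph of these surfaces and the regions is a tree.

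Build a space $\mathcal Y$ from a copy $\mathbb E_i$ of $\mathbb R^3$ for each $\Pi_i$ and a point for each region. For every boundary component of $\Pi_i$, lying over a circle $b$, join $h(b)\in\mathbb E_i$ to the point of the adjacent region by a unit segment. Then $\mathcal Y$ is a complete CAT(0) space on which the deck transformations act isometrically. In such a space, finitely supported random points have canonical barycentres. The distance between two barycentres is at most the expected distance between the random points [Stu].

For $x\in V(\tilde R)$, let $\psi(x)\in\mathcal Y$ be the point of its region. Edges of $E_0$ do not cross $W$, and other edges cross it at most once. By Lemma 6.4, $\psi$ changes by $\mathcal O(1)$ along any path of length at most $r$.

Take the random partition of $R$ from Proposition 6.3 and choose a centre in each part. For $x\in V(\tilde R)$, let $\xi(x)$ be the unique lift of the corresponding centre within distance $r$ of $x$. Adjacent vertices that lie over the same part have the same $\xi$. Let $\Psi(x)$ be the barycentre of $\psi(\xi(x))$. Then $\Psi$ commutes with deck transformations and stays within $\mathcal O(1)$ of $\psi$. Along each edge it changes by at most $\kappa=\mathcal O(\log g/r)\le\frac1{10}$.

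*The planar subgraph.* Fix $\Pi_0$, and let $p\colon\mathcal Y\to\mathbb E_0$ be the nearest-point projection. Let $\Sigma_0$ be the quotient of $\tilde\Sigma$ by the stabiliser of $\Pi_0$, and let $R_0$ and $G_0$ be the lifts of $R$ and $G$ to it. The map $f=p\circ\Psi$ is well defined on $V(R_0)$. Call an edge of $G_0$ *active* if $f$ is not constant on the corners of its quadrilateral.

If two points of $\mathcal Y$ have different projections, the geodesic between them meets $\mathbb E_0$. So $\Psi$ maps the corners of an active quadrilateral to within $2\kappa$ of $\mathbb E_0$. Distinct copies $\mathbb E_i$ are at distance at least two. Therefore distinct corners of active quadrilaterals lie over distinct vertices of $R$. Thus the active edges form a finite graph that projects isomorphically onto a subgraph $G^*$ of $G$.

The fundamental group of $\Sigma_0$ is the image of that of $\Pi$. So every cycle of $G^*$ is freely homotopic in $\Sigma$ to a closed curve in $\Pi$. As $\Pi$ has genus zero, all mod $2$ intersection numbers of such cycles vanish, including self-intersection numbers. Hence a regular neighbourhood of $G^*$ has genus zero, and $G^*$ is planar.

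*Its width.* Split each quadrilateral into two triangles and extend $f$ linearly over them. The images of the active quadrilaterals form a mod $2$ cycle in $\mathbb R^3$. The straight-line homotopy from $f$ to $p\circ\psi$ involves only finitely many non-constant quadrilaterals. It stays within $\mathcal O(1)$ of our sphere, so it avoids $0$. Up to degenerate triangles, it ends in the linear extension of $h$. So a generic ray from $0$ meets an odd number of active triangles.

Let $S$ be a set of active edges, and let $s$ be the number of vertices it shares with the other active edges. The boundary of the image of $S$ lies within distance $\kappa$ of $s$ points. Seen from $0$, it is covered by $s$ spherical caps of angular radius $\mathcal O(\kappa/\ell)$.

Suppose that $s\le c_4\ell/\kappa$ for a small constant $c_4$. Merging overlapping caps gives disjoint caps whose complement is connected and contains more than $3/4$ of all directions. On this complement, the parity with which a generic ray meets the image of $S$ is constant. Call it $\deg(S)$.

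If two disjoint sets and their union all satisfy this bound on $s$, then $\deg$ is additive on them, since the three complements share a generic direction. Single edges have degree $0$, and the set of all active edges has degree $1$. So $G^*$ has no branch-decomposition of width at most $c_4\ell/\kappa$. ∎

Lemma 6.5 and Proposition 2.8 give a grid minor of side $\Omega(\sqrt g\,r/\log g)$. This proves Theorem 6.1.

## 7 The treewidth of $H$-minor-free graphs

**Lemma 7.1.** If $G$ has treewidth $w\ge2$ and excludes $H$ and the $k$-grid as minors, then $w=\mathcal O((t+|E(H)|)\,k\log^cw)$.

*Proof.* Apply Proposition 2.3, and then apply Theorem 4.1 with $d=k$ to a component of maximum treewidth. There are no $k$-tiles, so $G$ is $w/(k\,\mathrm{polylog}(w))$-universal. But $G$ is not $(t+|E(H)|)$-universal. ∎

### 7.1 The Local Structure Theorem

A *rendition* of a graph in a surface writes the graph as a union of edge-disjoint subgraphs, called *cells*, and assigns a closed disc to each cell. Some vertices, called *nodes*, are placed at distinct points, and the nodes of a cell lie on the boundary of its disc. Two cells, and likewise their discs, meet only in common nodes. A cell with at least four nodes is a *vortex*.

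A *linear decomposition* of a vortex with nodes $v_1,\dots,v_q$, in boundary order, is a path-decomposition $(X_1,\dots,X_q)$ with $v_i\in X_i$. Its *adhesion* is $\max_i|X_i\cap X_{i+1}|$. The *majority side* of a separation of low order, with respect to a wall, is the side containing the rows that avoid the separator.

**Proposition 7.2** (Gorsky, Seweryn, and Wiederrecht [GSW]; see [GSTW, Section 4.2])**.** There are $a=\mathcal O(t^{112})$ and $b=\mathcal O(t^{115})$ with the following property. Let $G$ be $H$-minor-free, and let $M$ be a wall of order at least $b$ in $G$. Then there is a set $A$ of at most $a$ vertices such that $G-A$ has a rendition in a surface in which $H$ does not embed, and:

1. there are at most $t^2$ vortices, each with a linear decomposition of adhesion at most $a$;
2. if $P$ is a *part*, meaning a bag of such a decomposition or the vertex set of a non-vortex cell, then $P\cup A$ is not the majority side of the separation of order at most $3a+3$ that cuts it off.

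### 7.2 Proofs of the main results

*Proof of Theorem 1.1.* Assume that $w=\mathsf{tw}(G)$ exceeds a large constant multiple of $t^{118}$. Take a well-linked set $T$ of size $\Omega(w)$. Apply Lemma 2.1 to a subset of $T$ whose size is a large constant multiple of $t^{118}$.

By Lemma 7.1, the resulting subgraph contains a wall $M$ of order much larger than $a$ and $b$. By Lemma 2.1, no $T$-small side of order at most $3a+3$ is a majority side for $M$. Apply Proposition 7.2. Each part then contains at most $3a+3$ vertices of $T$. The surface $\Sigma$ has Euler genus at most $2g$, since $H$ embeds in every surface of larger Euler genus.

The set of nodes has rank $\lfloor|T|/4\rfloor$. Otherwise it lies in $C$ for a small separation $(C,D)$ of order less than $|T|/4$. List the parts so that the bags of each vortex appear consecutively and in order. For some initial segment with union $U$, the set $U\setminus(C\cup A)$ contains between $|T|/3$ and $|T|/2$ vertices of $T$. It is separated from the rest of $G$ by $C\cap D$, the set $A$, and at most one set $X_i\cap X_{i+1}$. This contradicts well-linkedness. So there is a well-linked set $T_0$ of $\Omega(w)$ nodes.

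We define a graph $G_1$ drawn in $\Sigma$, starting with the nodes. For each non-vortex cell, delete its nodes and check whether some remaining component is adjacent to three nodes. If so, add a new vertex adjacent to these three nodes. Otherwise, join two nodes whenever the cell contains a path between them with no inner node. Then $G_1$ is a minor of $G$.

Obtain $G^+$ from $G_1$ by drawing a *strip* in the disc of each vortex. This is a grid with $a$ rows and one column for each node $v_i$, with the top vertex of that column joined to $v_i$.

We claim that $\mathsf{tw}(G^+)=\Omega(w)$. Let $(C,D)$ be a separation of $G^+$ with separator $S$. Form $S'\subseteq V(G)$ from:

* the set $A$, the nodes in $S$, and the neighbours of the non-node vertices of $G_1$ in $S$;
* each node $v_i$ whose column meets $S$;
* for each strip, the sets $X_i\cap X_{i+1}$ at the columns $i$ where $S$ meets one fixed row, chosen to contain the fewest vertices of $S$.

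Then $|S'|\le a+4|S|$. Suppose that $G-S'$ has a path from a node in $C$ to a node in $D$. Some subpath lies in one cell, has no inner node, and joins a node in $C\setminus D$ to a node in $D\setminus C$. In a non-vortex cell this contradicts the construction of $G_1$. In a vortex, with ends $v_i$ and $v_j$, the columns $i$ and $j$ avoid $S$. So the fixed row meets $S$ in some column $l$ between them. The subpath must then meet $X_l\cap X_{l+1}\subseteq S'$, again a contradiction. Hence
$$\min\{|T_0\cap C|,|T_0\cap D|\}\le a+4|S|,$$
which proves the claim.

By Theorem 6.1, $G^+$ contains a wall of order $\Omega(w/(\sqrt g\log^cg))$. In each vortex disc choose a point beyond the last row of the strip. Every vertex of the strip is joined to this point by a curve that meets $G^+$ in at most $a$ vertices.

Mark each inner brick that does not bound a disc face, or whose disc contains a chosen point. By Lemma 5.1, $\mathcal O(t^2)$ bricks are marked. Discard the $\mathcal O(at^2)$ rows and columns that come within $2a+5$ bricks of a marked brick or of the perimeter.

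Each vertex of a remaining row or column is surrounded by more than $a$ disjoint cycles, inside a disc that contains no chosen point. So it belongs to no strip, and the remaining wall lies in $G_1$. Therefore $w=\mathcal O(\sqrt g\log^cg\cdot(k+t^{114}))$. The theorem follows because $g\le t^2$. ∎

*Proof of Theorem 1.2.* If $k\ge t^{118}$, use Theorem 1.1 and $g\le|E(H)|+2$. Otherwise $\mathsf{tw}(G)\le t^{\mathcal O(1)}$ by Theorem 1.3, and Lemma 7.1 gives the bound. ∎

*Proof of Proposition 1.4.* If $\min\{g,k\}$ is bounded by a constant, take the $(k-1)$-grid, or a single edge when $k=2$. Otherwise choose an even $N<g$ with $N=\Theta(\min\{g,k^2\})$, and an integer $r\ge1$ with $Nr^2<k^2$ and $r=\Theta(k/\sqrt N)$.

Take a cubic $\Omega(1)$-expander on $N$ vertices. Replace each vertex by an $r$-grid, and replace each edge by a matching between sides of the two grids, respecting their orientations. The result has orientable genus at most $N$ and fewer than $k^2$ vertices. So it excludes both $H$ and the $k$-grid.

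Consider a separation $(A,B)$ of order $s$. A grid with fewer than $r/4$ separator vertices has more than $3/4$ of its rows and of its columns within one of $A\setminus B$ and $B\setminus A$. Adjacent grids of this kind choose the same side. By expansion, all but $\mathcal O(s/r)$ grids choose the same side. A balanced separation therefore has order $\Omega(Nr)=\Omega(k\sqrt N)$. ∎

## References

[ABY] L. Auslander, T. A. Brown, J. W. T. Youngs. The imbedding of graphs in manifolds. *J. Math. Mech.* 12, 1963.

[BFU] A. Broder, A. Frieze, E. Upfal. Existence and construction of edge-disjoint paths on expander graphs. *SIAM J. Comput.* 23, 1994.

[CC15] C. Chekuri, J. Chuzhoy. Degree-3 treewidth sparsifiers. SODA 2015.

[CC16] C. Chekuri, J. Chuzhoy. Polynomial bounds for the grid-minor theorem. *J. ACM* 63, 2016.

[CCL+] H.-C. Chang, J. Conroy, H. Le, L. Milenković, S. Solomon, C. Than. Shortcut partitions in minor-free graphs. SODA 2024. arXiv:2308.00555.

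[CF] J. Conroy, A. Filtser. How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs. STOC 2025.

[CKS] C. Chekuri, S. Khanna, F. B. Shepherd. Multicommodity flow, well-linked terminals, and routing problems. STOC 2005.

[CN] J. Chuzhoy, R. Nimavat. Large minors in expanders. arXiv:1901.09349.

[CT] J. Chuzhoy, Z. Tan. Towards tight(er) bounds for the excluded grid theorem. *JCTB* 146, 2021.

[DFHT] E. Demaine, F. Fomin, M. Hajiaghayi, D. Thilikos. Subexponential parameterized algorithms on bounded-genus graphs and $H$-minor-free graphs. *J. ACM* 52, 2005.

[DH05] E. Demaine, M. Hajiaghayi. Bidimensionality, map graphs, and grid minors. arXiv:cs/0502070.

[DH08] E. Demaine, M. Hajiaghayi. Linearity of grid minors in treewidth with applications through bidimensionality. *Combinatorica* 28, 2008.

[GSTW] M. Gorsky, G. Stamoulis, D. Thilikos, S. Wiederrecht. Catching rats in $H$-minor-free graphs. SODA 2026. arXiv:2506.22857.

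[GSW] M. Gorsky, M. Seweryn, S. Wiederrecht. Polynomial bounds for the graph minor structure theorem. arXiv:2504.02532.

[Gu] L. Guth. Lipshitz maps from surfaces. *Geom. Funct. Anal.* 15, 2005.

[Haj] M. Hajiaghayi. A polynomial-time sixth-power excluded grid theorem. arXiv:2611.16755.

[Hax] P. Haxell. A note on vertex list colouring. *Combin. Probab. Comput.* 10, 2001.

[Kar] D. Karger. Random sampling and greedy sparsification for matroid optimization problems. *Math. Program.* 82, 1998.

[KK] K. Kawarabayashi, Y. Kobayashi. Linear min-max relation between the treewidth of an $H$-minor-free graph and its largest grid minor. *JCTB* 141, 2020.

[Kri] M. Krivelevich. Expanders – how to find them, and what to find in them. arXiv:1812.11562.

[KRV] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. *J. ACM* 56, 2009.

[KS] D. Karger, C. Stein. A new approach to the minimum cut problem. *J. ACM* 43, 1996.

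[LS] J. Lee, A. Sidiropoulos. Genus and the geometry of the cut graph. SODA 2010.

[MPW] D. Marx, M. Pilipczuk, K. Węgrzycki. Weighted treewidth on minor-free graphs: combinatorics and approximation. arXiv:2612.17200.

[Reed] B. Reed. Tree width and tangles: a new connectivity measure and some applications. *Surveys in Combinatorics*, 1997.

[RS86] N. Robertson, P. Seymour. Graph minors V. *JCTB* 41, 1986.

[RS91] N. Robertson, P. Seymour. Graph minors X. *JCTB* 52, 1991.

[RS95] N. Robertson, P. Seymour. Graph minors XIII. *JCTB* 63, 1995.

[RST] N. Robertson, P. Seymour, R. Thomas. Quickly excluding a planar graph. *JCTB* 62, 1994.

[RZ] S. Rao, S. Zhou. Edge disjoint paths in moderately connected graphs. *SIAM J. Comput.* 39, 2010.

[Stu] K.-T. Sturm. Probability measures on metric spaces of nonpositive curvature. *Contemp. Math.* 338, 2003.

[Tho] C. Thomassen. A simpler proof of the excluded minor theorem for higher surfaces. *JCTB* 70, 1997.
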